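\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\s}{\Sigma_{0,\infty}}
\DeclareMathOperator{\FV}{FV}
\DeclareMathOperator{\Fill}{Fill}
\begin{document}

\title{On the filling functions of the universal\\ mapping class group of genus zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Funar and Kapoudjian showed that their universal mapping class group of genus zero, $\B$, has a finite presentation. We give a quantitative form of this theorem with the optimal exponent: the Dehn function of $\B$ lies between $n^2$ and $n^2(\log n)^2$. In every dimension, the homological filling function of $\B$ is the Euclidean one up to a power of $\log n$. The same estimates hold for Thompson's group $V$.
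\end{abstract}

\section{Introduction}

The group $\B$ was introduced by Funar and Kapoudjian (\cite{FK}) in order to gather the mapping class groups of all holed spheres in a single group. It is an extension
\[1\to K^*_\infty\to\B\to V\to 1\]
of Thompson's group $V$ by a direct limit of pure mapping class groups. The main theorem of \cite{FK} states that $\B$ is finitely presented. Aramayona, Bux, Flechsig, Petrosyan and Wu (\cite{ABFPW}) later proved that it is of type ${\rm F}_\infty$. These results say that loops and cycles in $\B$ can be filled. We are concerned here with the size of the fillings.

\begin{definition}
Let $G$ be a group of type ${\rm F}_\infty$, and let $E$ be the universal cover of a $K(G,1)$ with finite skeleta.
\begin{enumerate}
\item The {\em area} of a word representing $1$ is the least number of defining relations needed to reduce it to the empty word. The {\em Dehn function} $\delta_G(n)$ is the largest area of such a word of length at most $n$.
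\item For an integral cellular $k$-cycle $z$ of $E$, let $\Fill(z)$ be the least $\ell^1$-norm of an integral chain with boundary $z$. The {\em homological filling function} $\FV^{k+1}_G(n)$ is the supremum of $\Fill(z)$ over the $k$-cycles of norm $|z|\leq n$.
\end{enumerate}
One writes $f\preceq g$ if $f(n)\leq Cg(Cn+C)+Cn+C$ for some $C$. Up to the associated equivalence, these functions depend only on $G$.
\end{definition}

Our main result, proved in Section 5, is the following.

\begin{theorem}\label{main}
\begin{enumerate}
\item The Dehn function of $\B$ satisfies
\[n^2\preceq\delta_\B(n)\preceq n^2(\log n)^2.\]
\item For every $k\geq1$ there is a constant $c_k$ such that
\[n^{1+1/k}\preceq\FV^{k+1}_\B(n)\preceq n^{1+1/k}(\log n)^{c_k}.\]
\end{enumerate}
\end{theorem}

Thus all the filling exponents of $\B$ are those of Euclidean space. We know of no earlier polynomial bound for any of these functions. We have not been able to decide whether the logarithms can be removed; in particular we do not prove that $\delta_\B$ is exactly quadratic.

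A loop of length $n$ in $\B$ involves a sphere with about $n$ holes. Mosher's quadratic inequality for a fixed surface (\cite{Mo}) therefore does not suffice, and one needs estimates which are uniform in the number of holes. We obtain them in an auxiliary graph $\X$, in which a whole block of holes can be moved at unit cost (Section 2). In Section 3 we contract $\B$ inside $\X$ along fellow travelling paths of linear length. In Section 4 we return from $\X$ to $\B$ by means of random balanced trees, and this is where the logarithms appear.

A simpler version of the argument applies to the quotient $V$ (Section 6).

\begin{theorem}\label{mainV}
The estimates of Theorem \ref{main} hold for Thompson's group $V$.
\end{theorem}

The Dehn functions of Thompson's groups $F$ and $T$ are quadratic, by theorems of Guba (\cite{Gu2}) and Migliorini (\cite{Mi}), and the same is conjectured for $V$. The known upper bounds for $\delta_V$ were $n^{11}$, due to Guba (\cite{Gu1}), and recently $n^6$, due to Lorrain (\cite{Lo}). Zaremsky asked whether the higher filling functions of Thompson's groups are Euclidean (see \cite{We}). Weis (\cite{We}) proved that they are polynomially bounded, by a different probabilistic method.

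Several ingredients of the proof have precedents. The flow of Section 3 is a variant for trees of the surgery on arcs used by Hatcher and Mosher (\cite{Ha,Mo}), whose Lipschitz properties were studied in \cite{DP,HPW}. Mosher's method was adapted to the braided Ptolemy-Thompson group in \cite{FK2}. The quantity which controls the length of our flow is modelled on Wilber's second lower bound for binary search trees (\cite{Wi}). The trees of Section 4 are the randomized search trees of Seidel and Aragon (\cite{SA}). The passage from a cone inequality to the Euclidean exponent follows Gromov and Wenger (\cite{Gr,Wen}).

\section{The construction}

Throughout, $C$ denotes a constant which may change from line to line. It is absolute, except in \S5.2, where it may depend on the dimension.

\subsection{The group $\B$ and its rigid structures}

We recall what is needed from \cite[Sections 2--4]{FK}. The surface $\s$ is made of pairs of pants glued along the infinite trivalent tree. A family of disjoint lines, which we call {\em seams}, separates it into a {\em visible} and a {\em hidden} side and cuts each pair of pants into two hexagons. The traces of these lines on a subsurface are also called seams. The circles and the visible side form the {\em canonical rigid structure} $r_*$. We distinguish one of its pairs of pants, $S_0$, and one boundary circle of $S_0$. The group $\B$ consists of the orientation preserving mapping classes which respect $r_*$ outside a compact set.

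The group $\B$ acts simply transitively on the isotopy classes of rigid structures which are canonical outside a compact set and have a distinguished pair of pants and boundary circle. We identify $g\in\B$ with the structure $gr_*$, whose distinguished pair of pants is $gS_0$.

\begin{definition}
\begin{enumerate}
\item A {\em core} of $g$ is a finite connected union $S$ of pairs of pants of $g$. Its boundary circles are its {\em holes}, and their number is its {\em level}. A core of $1$ is called {\em canonical}.
\item Two elements {\em agree outside} a common core $S$ if, after an isotopy, their rigid structures coincide on each component of $\s\setminus S$.
\end{enumerate}
\end{definition}

The group $\B$ is finitely presented on four generators $t,\pi,\alpha,\beta$. We denote by $d$ the word metric, by $|g|$ the length and by $\B(R)$ the ball of radius $R$. The elements $\alpha$ and $\beta$ generate Thompson's group $T$, which is the stabilizer of the visible side, and $\beta$ is the rotation of order three of $S_0$. The element $t$ is a twist about one hole of $S_0$, and $\pi$ braids the other two. We call $t^{\pm1},\pi^{\pm1}$ the {\em braiding letters}. Multiplying $g$ on the right by a braiding letter changes only the three seams which cross $gS_0$, and only inside $gS_0$. There is a canonical core $S^+\supset S_0$ of level $4$ such that, for each generator or inverse generator $u$, the elements $g$ and $gu$ agree outside $gS^+$, and $guS_0\subset gS^+$.

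We shall use the following known results.
\begin{itemize}
\item[(A)] An element of $F$ or $T$ given by two trees with $k$ leaves has length at most $Ck$ in that group (\cite{BCS,BCST}). In particular, suppose that $g,g'$ have the same visible side and agree outside a core of level $k$ containing $gS_0$ and $g'S_0$. Then $g^{-1}g'$ has length at most $Ck$ in $T$.
\item[(B)] The Dehn function of $T$ is quadratic (\cite{Mi}).
\item[(C)] The groups $\B$ and $V$ are of type ${\rm F}_\infty$ (\cite{ABFPW,Br}).
\end{itemize}

\begin{lemma}\label{support}
Among the common cores of $1$ and $g$ which contain $S_0$ and $gS_0$, and outside which $1$ and $g$ agree, there is a smallest one, $S_g$. If $d(g,g')=1$, then $S_g\cup gS^+=S_{g'}\cup gS^+$, and this core exceeds each of $S_g$, $S_{g'}$ by at most one pair of pants. Hence $S_g$ has level at most $|g|+3$.
\end{lemma}

\begin{proof}
A complementary component of the intersection of two such cores is a complementary component of one of them. So the family is stable under intersection. The core $S_g\cup gS^+$ belongs to the family attached to $g'$, and $S_{g'}\cup gS^+$ to the family attached to $g$. This gives the equality. Finally $gS^+$ is obtained from $gS_0$, and also from $g'S_0$, by adding one pair of pants.
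\end{proof}

\subsection{Polygons and exchanges}

Let $\Sigma$ be a core, with holes $\partial_0,\ldots,\partial_m$, and let $b_i\subset\partial_i$ be the visible half-circle.

\begin{definition}
\begin{enumerate}
\item A {\em polygon} is a disc $P\subset\Sigma$ with $P\cap\partial\Sigma=\bigcup b_i$, up to isotopy fixing $\partial\Sigma$. Its sides other than the $b_i$ are its {\em seams}. It orders the holes cyclically.
\item A {\em spanning tree} is a finite embedded tree $Y\subset\Sigma$ with $Y\cap\partial\Sigma=\bigcup b_i$. Thickening $Y$ gives a polygon.
\item Two polygons differ by an {\em exchange} if they come from spanning trees lying in an embedded graph of first Betti number one. We denote by $d_\Sigma$ the least number of exchanges between two polygons.
\end{enumerate}
\end{definition}

Two nested polygons are isotopic, since their seams cobound bigons. Hence {\em two spanning trees have the same polygon if they lie in a contractible finite complex} $Z\subset\Sigma$ with $Z\cap\partial\Sigma=\bigcup b_i$. This will be used repeatedly.

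\begin{lemma}\label{betti}
If two spanning trees lie in an embedded graph of first Betti number $k$, their polygons are at distance at most $k$.
\end{lemma}

\begin{proof}
Extend them to maximal trees of their union; this does not change the polygons. Two maximal trees differ in at most $k$ edges, which can be replaced one at a time.
\end{proof}

\begin{lemma}\label{cap}
Let $S\subset\Sigma$ be canonical cores. Suppose that every canonical seam of $\Sigma$ which misses $S$ is a seam of the polygon $P$. Then $P$ can be made canonical outside $S$ by an isotopy, and so has a trace $P|_S$. For two such polygons, $d_S(P|_S,P'|_S)\leq d_\Sigma(P,P')$.
\end{lemma}

\begin{proof}
Each component of $\Sigma\setminus S$ is a regular neighbourhood of a chain of holes joined by these seams. Near the chain $P$ is the visible strip along it, which gives the first assertion. Now cap off all holes but one in each component. The result is $S$ with collars attached, and we identify it with $S$ so as to respect the canonical visible side. Spanning trees remain spanning trees. We get a map on polygons which does not increase distances and takes $P$ to $P|_S$.
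\end{proof}

\subsection{The graph $\X$}

\begin{definition}
A vertex $[g,S]$ of $\X$ is obtained from an element $g\in\B$ and a core $S$ of $g$ by forgetting the circles interior to $S$, and forgetting which pair of pants and circle are distinguished. So it consists of $S$, the visible side, and the circles outside $S$. Its {\em level} is that of $S$. There are two kinds of edges:
\begin{enumerate}
\item an {\em expansion} joins $[g,S]$ to $[g,S']$, where $S'$ is $S$ with one more pair of pants;
\item an {\em exchange} joins $[g,S]$ to $[g',S]$, where $g,g'$ agree outside $S$ and their visible sides in $S$ differ by an exchange.
\end{enumerate}
\end{definition}

\begin{lemma}\label{types}
\begin{enumerate}
\item If $d(g,g')=1$ and $S$ is a core of $g$ containing $gS^+$, then $[g,S]$ and $[g',S]$ are at distance at most $C$ in $\X$.
\item There is a finite set $U\subset\B$, containing $1$, with the following properties. Each $u\in U$ preserves a core $S^u\in\{S_0,S^+\}$ and agrees with $1$ outside it. Each exchange joins vertices of the form $[g,S]$ and $[gu,S]$, with $u\in U$ and $gS^u\subset S$. Here the pants decomposition of $g$ in $S\setminus gS^u$ may be any one compatible with the visible side.
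\end{enumerate}
\end{lemma}

\begin{proof}
1. The two polygons have spanning trees which coincide outside $gS^+$ and form one of finitely many patterns inside it. Apply Lemma \ref{betti}.

2. The two polygons of an exchange are obtained from two disjoint discs $D',D''$ by joining them along one or the other of two disjoint bands. If one of the discs meets no hole, the polygons are equal. Otherwise the feet of the bands divide the holes along $D'$ into at most two intervals, and likewise for $D''$. Enclose each interval by a circle crossing $D'\cup D''$ in one arc. These circles bound a subsurface $S'$ of level at most $4$, outside which the polygons coincide. If $S'$ is an annulus, add a pair of pants to it.

Inside $S'$ the discs and bands form one of finitely many configurations, up to homeomorphism. Represent the first vertex by an element $g$ which maps $S_0$ or $S^+$ onto $S'$. Then $g^{-1}$ takes the second polygon to one of finitely many polygons of $S_0$ or $S^+$. For each of these choose a mapping class $u$ taking the canonical polygon to it, and extend $u$ rigidly.
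\end{proof}

\section{A contraction of $\B$ in the graph $\X$}

This section is devoted to the following statement, in which no logarithm occurs.

\begin{proposition}\label{contractX}
For every $R$ there are maps $f_0,\ldots,f_M$ from $\B(R)$ to the vertices of $\X$, with $f_0(g)=[g,gS_0]$ and $f_M(g)=[1,S_0]$, such that:
\begin{enumerate}
\item $f_j(g)$ and $f_j(g')$ are at distance at most $C$ when $d(g,g')=1$;
\item $f_j(g)$ and $f_{j+1}(g)$ are at distance at most $C$;
\item the level of $f_j(g)$, and the number of $j$ with $f_j(g)\neq f_{j+1}(g)$, are at most $C(|g|+1)$.
\end{enumerate}
\end{proposition}

Fix a canonical core $\Sigma$ containing $S_g\cup gS^+$ for all $g\in\B(R)$. The visible side of $g$ is then a polygon $P^g$ of $\Sigma$, and we write $P^*$ for the canonical one. Number the holes $\partial_0,\ldots,\partial_m$ in the canonical cyclic order, so that the seam from $\partial_m$ to $\partial_0$ crosses $S_0$. Let $p_i$ be the midpoint of $b_i$.

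Give $\Sigma$ a hyperbolic metric with geodesic boundary. Arcs with fixed endpoints on the boundary will be represented by geodesics, so that any two of them cross minimally.

\subsection{The slit flow}

For $1\leq i\leq m$, let $a_i$ be the canonical seam from $b_{i-1}$ to $b_i$, parametrized by the time interval $[i-1,i]$. For a polygon $P$, let $e_i(P)$ be the geodesic homotopic to the arc of $P$ which goes from $p_i$ to the point $p_j$ preceding it on $\partial P$. We call these the {\em edges} of $P$; their interiors are disjoint. Put
\[J(P)=\{i\geq1:\ e_i(P)\neq e_i(P^*)\}.\]
Thus $i\notin J(P)$ exactly when $a_i$ is a seam of $P$. In that case $a_i$ meets no edge of $P$. Together with $e_i(P)$ and halves of $b_{i-1}$ and $b_i$, it bounds a quadrilateral $Q_i$ which no edge of $P$ and no $a_j$ enters.

\begin{definition}
Let $P$ be a polygon and $s\in[0,m]$.
\begin{enumerate}
\item The {\em slit} at time $s$ is the part of $\bigcup_{i\in J(P)}a_i$ with parameter at most $s$.
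\item Each $p_i$ with $i\geq1$ has a {\em tether}, unless $i\in J(P)$ and $i\leq s$. The tether is the segment of $e_i(P)$ from $p_i$ to its first point on the slit, or all of $e_i(P)$ if there is no such point.
\item The tree $Y_s(P)$ is the union of the $b_i$, the slit and the tethers. Its polygon is denoted $P_s$.
\end{enumerate}
\end{definition}

This union is indeed a spanning tree. The arcs $b_0,\ldots,b_{\lfloor s\rfloor}$ are joined in a chain, by $a_i$ for $i\in J(P)$ and by $e_i(P)$ otherwise, and the unfinished part of the slit is attached to this chain. Every other $b_i$ is attached by its tether either to the slit or to its predecessor in $P$, and the sequence of predecessors leads to $b_0$.

Adding the $Q_i$, $i\notin J(P)$, to $Y_s(P)$ gives a contractible complex. It follows that
\begin{equation}\label{ends}
P_0=P,\qquad P_m=P^*,\qquad a_i\mbox{ is a seam of every }P_s\mbox{ if }i\notin J(P).
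\end{equation}

\begin{lemma}\label{lip}
If $g,g'\in\B(R)$ and $d(g,g')=1$, then $d_\Sigma(P^g_s,P^{g'}_s)\leq C$ for all $s$.
\end{lemma}

\begin{proof}
Put $P=P^g$ and $P'=P^{g'}$. One has $e_i(P)=e_i(P')$ except for at most three indices. The edges of $P$ cross those of $P'$ a bounded number of times in all, since the seams differ only inside $gS_0$, according to a fixed pattern.

An edge of $P$ meets $a_j$ only if $j\in J(P)$. So a tether stops at its first point on any of $a_1,\ldots,a_m$ with parameter at most $s$, and a common edge carries the same tether in both trees. Hence $Y_s(P)\cup Y_s(P')$ is obtained from $Y_s(P)$ by adding at most two arcs for each exceptional index $i$. One is the part of $a_i$ already drawn, if $i\in J(P')\setminus J(P)$; it misses the edges of $P$. The other is the tether on $e_i(P')$; its interior misses both slits and crosses the edges of $P$ a bounded number of times. The first Betti number of the union is therefore bounded, and Lemma \ref{betti} applies.
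\end{proof}

\subsection{Records and flips}

The slit may cross the edges of $P^g$ exponentially many times. We now introduce a better measure of its length.

By a {\em triangulation} $\tau$ we mean a geodesic triangulation of $\Sigma$ with vertices $p_0,\ldots,p_m$, the boundary loops being edges. As the vertices are on the boundary, the three sides of a triangle are distinct edges. Fix $J\subset\{1,\ldots,m\}$. The triangulation cuts the arcs $a_i$, $i\in J$, into {\em chords} $c_1,c_2,\ldots$, numbered in the order of time. Each chord cuts off a corner of its triangle, which lies on its left or on its right.

\begin{definition}
\begin{enumerate}
\item A chord is a {\em record} if it is farther from its corner than all earlier chords cutting off the same corner.
\item The word $W(\tau)$ lists the records in order. The letter of a record consists of its corner and of the side, left or right, on which this corner lies.
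\item A {\em run} is a word whose letters have the same side and distinct corners. We write $\nu(W)$ for the least number of runs whose concatenation is $W$, and $\nu_J(\tau)=\nu(W(\tau))$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{flip}
If $\tau$ and $\tau'$ differ by a flip, then $|\nu_J(\tau)-\nu_J(\tau')|\leq2$.
\end{lemma}

\begin{proof}
Let $Q$ be the quadrilateral of the flip, with corners $1,2,3,4$, and let $13$ be the diagonal in $\tau$. A passage of the arcs through $Q$ either cuts off a corner of $Q$, or joins opposite sides. Call it {\em transversal} in the second case.

Suppose that there is a transversal passage. The first one gives two records, with opposite sides. So $W(\tau)=W_1xyW_2$, no run contains both $x$ and $y$, and
\[\nu(W_1)+\nu(W_2)\leq\nu_J(\tau)\leq\nu(W_1)+\nu(W_2)+2.\]
Write $W(\tau')=W_1'x'y'W_2'$ in the same way. If there is no transversal passage, let $W_1,W_1'$ be the whole words. It suffices to show that $\nu(W_i)=\nu(W_i')$.

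Before the first transversal passage one can form a word of records $\overline W$ in which $Q$ is a single cell with four corners. The word $W_1$ is obtained from $\overline W$ by replacing each letter at the corner $1$ or $3$ by two letters with the same side, one for each half of that corner. One recovers $\overline W$ by deleting the letters of one half of each of these two corners. Both operations take runs to runs. So $\nu(W_1)=\nu(\overline W)$, and likewise $\nu(W_1')=\nu(\overline W)$.

Since the arcs are disjoint, all transversal passages join the same two sides, say $23$ and $41$. After the first one, a passage through $Q$ gives a record in just six cases. Either it cuts off one of the four corners of $Q$ and is the farthest from it so far, or it is the transversal passage nearest so far to the side $12$, or to the side $34$. Each case gives exactly one record, and the six cases correspond to the six corners of the two triangles. This holds for both diagonals, and the side of the record does not depend on the diagonal. Thus $W_2$ and $W_2'$ differ only by a renaming of the corners.
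\end{proof}

\begin{lemma}\label{count}
For $g\in\B(R)$ and $J=J(P^g)$, there is a triangulation $\tau_g$ containing the edges of $P^g$ such that $|J|+\nu_J(\tau_g)\leq C|g|$.
\end{lemma}

\begin{proof}
The edges of $P^g$ cut $\Sigma$ into two discs. The visible one has corners $p_i$. The hidden one has two corners $p_i^-,p_i^+$ at each $p_i$, before and after the loop $\partial_i$.

A circle of $g$ interior to $\Sigma$ separates from $gS_0$ an interval of holes, say from $\partial_i$ to $\partial_j$. Draw the visible diagonal $p_ip_j$ (which may be an edge already) and the hidden diagonal $p_i^-p_j^+$. They form a bigon isotopic to the circle. The diagonals so obtained do not cross. They leave at most two cells for each pair of pants, with at most six sides for $gS_0$ and at most four for the others. Triangulate the cells of $gS_0$ arbitrarily. In every other quadrilateral draw the diagonal issuing from its first corner. This defines $\tau_g$.

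Suppose that $d(g,g')=1$. Then $\tau_g$ and $\tau_{g'}$ share the bigons or boundary loops attached to the four holes of $gS^+$, and they coincide beyond them. What remains is a four-holed sphere with at most eight vertices. In it, each triangulation consists of four edges of the polygon and of diagonals of the two complementary discs. Up to homeomorphism there are finitely many such pairs of triangulations. Since flip graphs are connected (\cite{Ha}), $\tau_g$ and $\tau_{g'}$ differ by at most $C$ flips. Hence $\tau_1$ and $\tau_g$ differ by at most $C|g|$ flips.

In $\tau_1$ the arc $a_i$ runs in the hidden disc, parallel to the side $e_i(P^*)$. It turns around $p_{i-1}^+$, crosses the triangle on that side, and turns around $p_i^-$. So its records form at most three runs, and $\nu_J(\tau_1)\leq3|J|$. Finally $|J|\leq3|g|$, and Lemma \ref{flip} concludes.
\end{proof}

\subsection{The length of the flow}

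\begin{lemma}\label{band}
Let $\tau$ be a triangulation containing the edges of $P$, and let $J=J(P)$. There is a set of at most $\nu_J(\tau)+2|J|+2$ {\em break times}, including $0$ and $m$, such that $d_\Sigma(P_{s_0},P_s)\leq3$ whenever $s_0<s_1$ are consecutive break times and $s\in[s_0,s_1]$.
\end{lemma}

\begin{proof}
Decompose $W(\tau)$ into $\nu_J(\tau)$ runs. The break times are $0$, $m$, the times $i-1$ and $i$ for $i\in J$, and the starting time of the first record of each run. Write $Y_s=Y_s(P)$.

The polygon changes only when the tip of the slit reaches an edge of $\tau$. At such a moment at most one tether is shortened or deleted, and the change is at most one exchange. So it suffices to prove that $d_\Sigma(P_{s_0},P_s)\leq2$ when $s_0<s<s_1$ and the tip is on an edge at time $s$.

Let $\gamma=c_k\cdots c_l$ be the part of the slit drawn between $s_0$ and $s$. The records among $c_k,\ldots,c_{l+1}$ belong to one run. They have distinct corners, all on the left, say. Moreover $c_k$ is a record or starts on $\partial\Sigma$.

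{\bf Step 1: $\gamma$ follows a wall.} Let $k\leq j\leq l+1$. Consider the corner cut off by $c_j$ and the earlier chords which cut it off. One of these objects lies to the left of $c_j$, for otherwise $c_j$ would be a record with its corner on the right. Call the nearest one the {\em neighbour} of $c_j$.

The region between $c_j$ and its neighbour contains no earlier chord. Its two other sides are segments of edges, which we call {\em rungs}. The rung at an endpoint of $c_j$ goes to the left until it first meets a vertex or an earlier point of the slit. Hence the regions of consecutive chords share a rung, and there are three possibilities:
\begin{itemize}
\item[(a)] the neighbours are consecutive corners around one vertex;
\item[(b)] the neighbour of $c_j$ is $c_{q-j}$, with the opposite direction, for a fixed $q$;
\item[(c)] the neighbour of $c_j$ is $c_{j-q}$, with the same direction, for a fixed $q>0$.
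\end{itemize}
In case (a) the vertex is on the boundary, so $\gamma$ passes each end of an edge at this vertex at most once. Thus $\gamma$ crosses the edges of $P$ at most twice. The graph $Y_{s_0}\cup\gamma$ contains $Y_s$ and has first Betti number at most $2$, and we are done.

{\bf Step 2: the wall is older than $\gamma$.} We claim that in cases (b) and (c) all the neighbours precede $c_k$. In case (b) their indices decrease, so this is clear. If it fails in case (c), then $k+q\leq l+1$ and $c_k$ is the neighbour of $c_{k+q}$. These two chords start on the same edge, which is interior. So $c_k$ is a record, and its corner is on its left. The chord $c_{k+q}$ lies to its right, hence farther from that corner. Therefore one of $c_{k+1},\ldots,c_{k+q}$ is a second record at the same corner, a contradiction.

The neighbours are also distinct. If $c_{j'}$, with $j<j'\leq l+1$, entered the region of $c_j$, then its neighbour, which precedes $c_k$, could only be that of $c_j$. So this does not happen. Consequently the regions of $c_k,\ldots,c_l$ form an embedded band. One long side of the band is $\gamma$, and the other, the {\em wall}, belongs to the slit at time $s_0$.

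{\bf Step 3: the tethers move in one block.} A tether of $Y_{s_0}$ cannot cross the wall. So if it meets $\gamma$ after the initial point of $\gamma$, it comes from the right, runs along a rung, and ends on the wall. Let $\rho_1,\ldots,\rho_r$ be these rungs, in order along $\gamma$. The tree $Y_s$ is obtained from $Y_{s_0}$ by deleting them and adding $\gamma$. If $r=0$, the polygon does not change.

Otherwise, consider the part of the band from $\rho_1$ onwards. It is a disc which meets $Y_{s_0}$ in a tree, made of a segment of the wall and the $\rho_i$. Its union with $Y_{s_0}$ is thus contractible. This union contains the spanning tree $Y'$ obtained from $Y_{s_0}$ by deleting $\rho_2,\ldots,\rho_r$ and adding the part of $\gamma$ after $\rho_1$. So the polygon of $Y'$ is $P_{s_0}$. Finally $Y_s$ is obtained from $Y'$ by replacing $\rho_1$ with the initial part of $\gamma$, which is one exchange.
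\end{proof}

\subsection{Proof of Proposition \ref{contractX}}

The sequence is built in three stages:
\[[g,gS_0]\ \longrightarrow\ [g,S_g]\ \longrightarrow\ [1,S_g]\ \longrightarrow\ [1,S_0].\]
All the cores used for $g$ lie in $S_g$, so Lemma \ref{support} bounds the levels.

{\bf Expanding.} Label each pair of pants of $g$, other than $gS_0$, by the set of ends of $\s$ lying behind it as seen from $gS_0$. List all the labels which occur inside $S_g$, for all $g\in\B(R)$, so that each set precedes its proper subsets. At step $j$, the core $S_g^j$ consists of $gS_0$ and of the pairs of pants of $g$ in $S_g$ whose labels are among the first $j$. Each step is trivial or is one expansion, and at most $|g|$ steps are nontrivial.

If $d(g,g')=1$, the pairs of pants outside $gS^+$ are common to $g$ and $g'$ and have the same labels. By Lemma \ref{support}, $S_g^j\cup gS^+=S_{g'}^j\cup gS^+$. Property 1 follows from Lemma \ref{types}(1) and two expansions.

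{\bf Flowing.} A canonical seam of $\Sigma$ which misses $S_g$ is an $a_i$ with $i\notin J(P^g)$. By (\ref{ends}) and Lemma \ref{cap}, the polygon $P^g_s$ is canonical outside $S_g$. It thus defines a vertex $x_s(g)$ with core $S_g$, and $x_0(g)=[g,S_g]$, $x_m(g)=[1,S_g]$. If $d(g,g')=1$, expand both cores to $S_g\cup gS^+$. Lemmas \ref{lip} and \ref{cap} then show that $x_s(g)$ and $x_s(g')$ are at bounded distance.

By Lemmas \ref{count} and \ref{band}, each $g$ has at most $C(|g|+1)$ break times. List the break times of all the elements of $\B(R)$ in increasing order. At step $j$, send $g$ to $x_s(g)$, where $s$ is the last break time of $g$ not exceeding the $j$-th time of the list. By Lemmas \ref{band} and \ref{cap}, this rounding moves a vertex by at most $3$, and so does each step. The three properties follow.

{\bf Shrinking.} List the canonical pairs of pants of $\Sigma\setminus S_0$ by decreasing distance from $S_0$. At step $j$, remove the $j$-th one from the core if it is present. At most $|g|$ steps are nontrivial, and the cores of adjacent elements always differ by at most two pairs of pants. \qed

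\section{$\B$ versus the graph $\X$}

To pass from a vertex $x=[g,S]$ to an element of $\B$, one must choose a pants decomposition of $S$ compatible with the visible side, and a distinguished pair of pants and circle. This amounts to dividing the cyclically ordered holes of $S$ into three intervals, one of them distinguished, and then bisecting the intervals repeatedly.

\begin{definition}
The {\em label} of a hole of $S$ is the set of ends behind it. Fix a total order on the set of all labels, and give each seam of $S$ the rank of the hole which precedes it.
\begin{enumerate}
\item The {\em search tree} of an interval of holes is obtained by cutting the interval at its highest internal seam, and repeating this in both parts. The intervals which appear are its {\em nodes}.
\item The element $\sigma(x)\in\B$ is obtained by cutting the holes of $S$ at the three highest seams, and using the search tree in each of the three intervals. The distinguished interval is the one following the highest seam. The nodes of these three trees are the {\em nodes of} $x$.
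\end{enumerate}
\end{definition}

\begin{lemma}\label{treap}
Let $\Omega$ be a set of at most $N$ vertices of $\X$, each of level at most $N$. The order can be chosen so that, for all adjacent $x,x'\in\Omega$, one has $\sigma(x)^{-1}\sigma(x')=vuv'$, where $u\in U$ and $v,v'$ have length at most $C\log N$ in $T$.
\end{lemma}

\begin{proof}
Order the labels occurring in $\Omega$ uniformly at random. If a seam $z$ is internal to a node which is cut at $y$, then $y$ is a running maximum in one of the two sequences of seams read around the polygon from $z$. The number $Z$ of running maxima in a random sequence of length $l\leq N$ satisfies
\[\mathbb{E}\,2^Z=\prod_{i=1}^{l}(1+1/i)\leq N+1.\]
There are at most $2N^2$ sequences to consider. By Markov's inequality, there is an order for which each seam of each $x\in\Omega$ is internal to at most $C\log N$ nodes. Fix such an order.

Let $I$ be an interval of holes of $x\in\Omega$. A maximal node of $x$ contained in $I$ is one of the three initial nodes, or its parent has a bounding seam of $I$ as an internal seam. So $I$ is a union of at most $C\log N$ nodes of $x$. The bounding seams of a node are higher than its internal seams. Hence each of these nodes is also a node of the search tree of $I$, and it is subdivided there in the same way.

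Suppose that $x,x'$ differ by an exchange. Write $x=[g,S]$ and $x'=[gu,S]$ as in Lemma \ref{types}(2), using the search trees for the three or four intervals cut off by $gS^u$. By the preceding paragraph, $g$ and $\sigma(x)$ agree outside a core of level at most $C\log N$, which contains both distinguished pairs of pants. They have the same visible side, so (A) applies. The same holds for $gu$ and $\sigma(x')$.

Suppose that $x'$ is an expansion of $x$, a hole $y$ being replaced by $y'$ and $y''$. The other holes form an interval $I$. Represent $x'$ by the element $g$ whose distinguished pair of pants is bounded by $y,y',y''$, with the search tree on $I$. Then (A) applies to $g$ and $\sigma(x)$, as well as to $g$ and $\sigma(x')$, and we take $u=1$.
\end{proof}

\begin{proposition}\label{contract}
Let $R\geq2$, let $A\subset\B(R)$ be nonempty, and put $\lambda=C\log(R|A|)$ for a suitable constant $C$. There are maps $h_0,\ldots,h_M:A\to\B$, with $h_0(g)=g$ and $h_M(g)=1$, such that:
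\begin{enumerate}
\item $d(h_j(g),h_j(g'))\leq\lambda\,d(g,g')$;
\item $d(h_j(g),h_{j+1}(g))\leq\lambda$;
\item for each $g$ there are at most $CR$ indices $j$ with $h_j(g)\neq h_{j+1}(g)$.
\end{enumerate}
In 2, and in 1 when $d(g,g')=1$, the two elements are joined by a word of length at most $\lambda$ with at most $C$ braiding letters.
\end{proposition}

\begin{proof}
Enlarge $A$ by a geodesic between each pair of its points, and apply Proposition \ref{contractX} to $\B(2R)$. Let $\Omega$ consist of the vertices $f_j(g)$, for $g$ in the enlarged set, together with one path of bounded length for each pair of them occurring in properties 1 and 2 of that proposition. By its property 3, the size of $\Omega$ and the levels of its vertices are at most $(R|A|)^C$. Choose the order by Lemma \ref{treap}, and take the maps $\sigma\circ f_j$. Since $\sigma[g,gS_0]\in g\langle\beta\rangle$, one more step at each end gives the required $h_0$ and $h_M$.
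\end{proof}

\section{The group $\B$ has almost Euclidean filling functions}

We prove the upper bounds of Theorem \ref{main} in \S5.1 and \S5.2, and the lower bounds in \S5.3.

\subsection{The Dehn function}

\begin{lemma}\label{cell}
For each $K$ there is a constant $C_K$ such that a word of length $\lambda$ which represents $1$ and has at most $K$ braiding letters has area at most $C_K\lambda^2$.
\end{lemma}

\begin{proof}
By (B) we may assume that there is a braiding letter. By Lemma \ref{support}, the union $\Sigma$ of the cores $S_g$, for $g$ on the loop, has level at most $\lambda+3$. Mark those canonical seams of $\Sigma$ which are among the three seams crossing the distinguished pair of pants when some braiding letter is applied. Between $3$ and $3K$ seams are marked. The others are seams of every vertex of the loop, and they join the holes into at most $3K$ chains.

Let $S\subset\Sigma$ be the complement of a regular neighbourhood of the chains. As in Lemma \ref{cap}, the visible sides of all the vertices coincide outside $S$. Fix a compatible pants decomposition of $\Sigma\setminus S$.

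Consider a braiding letter $u$, leading from $g$ to $gu$. The pair of pants $gS_0$ misses the unmarked seams, so it lies in $S$ up to isotopy. There is therefore an element $gf$, canonical outside $\Sigma$, with the same visible side and the same distinguished pair of pants and circle as $g$, which uses the fixed decomposition of $\Sigma\setminus S$. Here $f$ belongs to the subgroup $H\cong F^3$ of $T$ which preserves each hole of $S_0$. By (A), it has length at most $C\lambda$ in $H$.

The twist $t$ centralizes $H$, and $\pi$ exchanges two of its factors. Conjugating one generator of $H$ at a time, we replace the letter $u$ by $fuf'$, where $f'=u^{-1}f^{-1}u$. This costs area $C\lambda$, and $f,f'$ are words of length at most $C\lambda$ in $\alpha,\beta$.

Do this for all the braiding letters. The subwords between cyclically consecutive braiding letters are now words of length at most $C\lambda$ in $\alpha,\beta$. Each of them joins two elements which agree outside $S$ and have their distinguished pairs of pants in $S$. By (A) and (B), it can be replaced by a word of length at most $CK$, at the cost of area $C\lambda^2$. The remaining loop has length bounded in terms of $K$.
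\end{proof}

Now take a loop of length $n\geq2$ based at $1$, and apply Proposition \ref{contract} to its set of vertices, with $R=n$. Choose the connecting words so that they depend only on their endpoints. The loop is then filled by the quadrilaterals
\[h_j(g),\quad h_j(g'),\quad h_{j+1}(g'),\quad h_{j+1}(g),\]
where $gg'$ is an edge of the loop. Such a quadrilateral has area zero unless $g$ or $g'$ moves at step $j$. So at most $Cn^2$ of them contribute. Each has length at most $C\log n$ and at most $C$ braiding letters. Lemma \ref{cell} gives
\[\delta_\B(n)\leq Cn^2(\log n)^2.\]

\subsection{The higher filling functions}

By (C), we may choose the complex $E$ with vertex set $\B$. Assign equivariantly a base vertex to each cell. The {\em diameter} of a chain is that of the set of its base vertices.

\begin{lemma}[Cone inequality]\label{cone}
Let $k\geq1$ and $n,D\geq2$. A $k$-cycle $z$ of norm at most $n$ and diameter at most $D$ satisfies $\Fill(z)\leq CnD(\log nD)^C$.
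\end{lemma}

\begin{proof}
Let $\Delta_*$ be the normalized standard resolution of $\Z$ over $\Z\B$. Its simplices are the tuples of elements of $\B$, those with two equal consecutive entries being zero. Choose an equivariant chain map $\psi:C_*(E)\to\Delta_*$ which is the identity in degree zero. Define an equivariant chain map $\phi$ in the other direction inductively, by letting $\phi(\xi)$ be a filling of least norm of $\phi(\partial\xi)$. Then $\phi\psi$ is equivariantly homotopic to the identity. Since $E$ has finitely many orbits of cells in each dimension, this homotopy and $\psi$ are bounded in each degree, and the simplices of $\psi(z)$ have bounded diameter.

Let $M_k(r)\geq1$ be the least such bound for $|\phi(\xi)|$ over the $k$-simplices $\xi$ of diameter at most $r$. It is finite, because these simplices form finitely many orbits. One has $M_1(r)\leq Cr$ and
\begin{equation}\label{M}
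M_{k+1}(r)\leq1+\FV_\B^{k+1}\big((k+2)M_k(r)\big).
\end{equation}

Translate $z$ near $1$, and apply Proposition \ref{contract} to the set of vertices of $\psi(z)$. The prism homotopy between $h_j$ and $h_{j+1}$ sends $(g_0,\ldots,g_k)$ to
\[\sum_i(-1)^i\big(h_j(g_0),\ldots,h_j(g_i),h_{j+1}(g_i),\ldots,h_{j+1}(g_k)\big).\]
Its $i$-th term vanishes unless $g_i$ moves at step $j$. Summing over $j$, we see that $\psi(z)$ bounds a chain of norm at most $CnD$, whose simplices have diameter at most $C\log nD$. Applying $\phi$ gives
\begin{equation}\label{pre}
\Fill(z)\leq CnD\,M_{k+1}(C\log nD).
\end{equation}

It remains to show that every $M_k$ is polynomially bounded. Assume this for $M_k$. A cycle of norm $n$ is the sum of its connected components, which have diameter at most $Cn$. By (\ref{M}) and (\ref{pre}), the function $\FV^{k+1}_\B$ is finite, and for large $n$
\[\FV_\B^{k+1}(n)\leq Cn^2\big(1+\FV_\B^{k+1}((\log n)^C)\big).\]
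Induction on $n$ gives $\FV_\B^{k+1}(n)\leq Cn^3$. By (\ref{M}), $M_{k+1}$ is polynomially bounded.
\end{proof}

We prove the upper bound in Theorem \ref{main}(2) by induction on $k$. For $k=1$, apply Lemma \ref{cone} to the connected components of the cycle.

Let $k\geq2$ and $p=1+1/k$. Fix $\eta\in(0,1)$ with $2\big(\frac{1+\eta}{2}\big)^p<1$, and let $N$ be large. By induction there is $L\leq(\log N)^C$, $L\geq1$, such that $\Fill(y)\leq L|y|^{k/(k-1)}$ whenever $y$ is the boundary of a $k$-chain of norm at most $N$. Among the nonzero $k$-cycles of norm at most $N$, choose $z$ maximizing $\mu=\Fill(z)/|z|^p$, and put $n=|z|$. We must show that $\mu\leq(\log N)^C$.

Let $c$ bound the distance between the base vertices of two $k$-cells whose boundaries share a $(k-1)$-cell. Fix a base vertex $x$ of $z$. Let $z_r$ be the part of $z$ based within distance $cr$ of $x$, and put $v_r=|z_r|\geq1$. Since $z$ is a cycle,
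\[|\partial z_r|\leq C(v_{r+1}-v_r).\]
Suppose that $v_r\leq n/2$ and that $\partial z_r=\partial w$ with $|w|\leq\eta v_r$. Then $z$ is the sum of the cycles $z_r-w$ and $z-z_r+w$. Their norms are at most $(1+\eta)v_r$ and $n-(1-\eta)v_r$, hence at most $N$. The sum of the $p$-th powers of these two bounds is a convex function of $v_r$, which equals $n^p$ at $0$ and is less than $n^p$ at $n/2$. We obtain $\Fill(z)<\mu n^p$, which is absurd.

So $\Fill(\partial z_r)>\eta v_r$ as long as $v_r\leq n/2$. In this range,
\[v_{r+1}-v_r\geq\frac{v_r^{1-1/k}}{CL},\qquad\mbox{hence}\qquad v_{r+1}^{1/k}-v_r^{1/k}\geq\frac1{CL}.\]
The ball of radius $CLn^{1/k}$ about $x$ therefore carries more than half of $z$. As $x$ is arbitrary, any two such balls meet, and $z$ has diameter at most $CLn^{1/k}$. Lemma \ref{cone} now gives $\mu\leq(\log N)^C$.

\subsection{The lower bounds}

The group $\B$ acts through $V$ on the Cantor set of ends. For the dyadic measure, each element has a locally constant derivative, which is a power of $2$. Choose ends $\xi_0,\ldots,\xi_k$ and elements $w_0,\ldots,w_k\in T$, with disjoint supports in the Cantor set, such that $w_i$ fixes $\xi_i$ with derivative $1/2$. By the chain rule, the map
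\[g\mapsto\big(\log_2(g^{-1})'(\xi_i)\big)_{0\leq i\leq k}\in\Z^{k+1}\]
is Lipschitz. It is a left inverse of the embedding $(n_i)\mapsto\prod w_i^{n_i}$.

Both maps extend to chain maps between $E$ and the cubulation of $\mathbb{R}^{k+1}$, bounded in each degree, and the composite on $\mathbb{R}^{k+1}$ is boundedly homotopic to the identity. The boundary of a cube of side $l$ gives a $k$-cycle in $E$ of norm $O(l^k)$. A filling of it of norm $v$ gives a filling of the boundary of the cube of norm $O(v+l^k)$. Hence $l^{k+1}=O(v+l^k)$, and $n^{1+1/k}\preceq\FV^{k+1}_\B(n)$. For $k=1$ the cycle is a loop, so that $n^2\preceq\delta_\B(n)$ as well. This ends the proof of Theorem \ref{main}. \qed

\begin{remark}
Proposition \ref{contractX} fills a loop of length $n$ with $O(n^2)$ loops of bounded length in $\X$. The whole loss thus comes from the depth of the search trees in Lemma \ref{treap}. One might hope to realize each run by a bounded number of generators, on average. The analogous statement for binary search trees was Wilber's conjecture, which has recently been refuted (\cite{CQW}). This suggests, but does not prove, that a quadratic bound would need a further idea.
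\end{remark}

\section{The group $\B$ and Thompson's group $V$}

Filling inequalities do not pass to quotients, so Theorem \ref{mainV} needs an argument. Only the slit flow has to be replaced.

\begin{proof}[Proof of Theorem \ref{mainV}]
The elements of $V$ are the rigid structures modulo $K^*_\infty$. Such a class remembers the planar tree of the structure, and the sets of ends cut off by its circles. In the quotient graph $\X_V=K^*_\infty\backslash\X$, a polygon is just a cyclic order on the holes, and a seam is a pair of consecutive holes. Moving one interval of holes to another place is an exchange. So permuting a bounded number of intervals takes a bounded number of exchanges.

Lemma \ref{support} holds for $V$, the core $S_g$ now corresponding to the range tree of the reduced diagram of $g$. The first and third stages in the proof of Proposition \ref{contractX} are unchanged.

For the second stage, order the ends linearly in the canonical way, starting from a seam which crosses $S_0$. The holes of $S_g$ have two linear orders: the canonical one, and the one given by $g$, starting from its distinguished circle. Given an end $s$, list first the holes whose least end is at most $s$, in the canonical order, and then the other holes, in the order of $g$. This defines a vertex $x_s(g)$ with core $S_g$. As $s$ increases, one passes from $[g,S_g]$ to $[1,S_g]$ in at most $|g|+3$ steps, each of which moves a single hole.

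Let $d(g,g')=1$, and form the same lists on the core $S_g\cup gS^+=S_{g'}\cup gS^+$. For each of $g$ and $g'$, this changes the vertex by at most one expansion and the displacement of one hole. On this core the orders of $g$ and $g'$ differ by a permutation of four intervals, and this remains true of their restrictions to any set of holes. So $x_s(g)$ and $x_s(g')$ are at bounded distance. Proposition \ref{contractX} thus holds for $V$ and $\X_V$.

The labels are invariant under $K^*_\infty$, so $\sigma$ descends to a map from the vertices of $\X_V$ to $V$. The proofs of Lemmas \ref{treap} and \ref{cell} apply with cyclic orders in place of polygons. The rest of Sections 4 and 5 uses only these statements, the results (A)--(C), and the action on the Cantor set.
\end{proof}

\end{document}
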